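# A polynomial Burago–Zalgaller theorem and universal triangulations in every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed orientable surface glued from $n$ Euclidean triangles has a piecewise linear isometric embedding in $\mathbb R^3$ with at most $n^C$ triangles, where $C$ is an absolute constant. The bound does not depend on the lengths or angles of the given triangles. It follows that a single triangulation, of size polynomial in $g$ and $m$, realizes in $\mathbb R^3$ every polyhedral metric of genus $g$ with at most $m$ cone points. In particular, all translation surfaces of a given genus share a universal triangulation. This answers a question of Lazarus and Tallerie.

## 1. Introduction

A *polyhedral surface* is a closed connected surface $S$ obtained by gluing Euclidean triangles along sides of equal length. Its *cone points* are the points of total angle different from $2\pi$. A *PL isometric embedding with $M$ triangles* is an injective map $S\to\mathbb R^3$ that is an isometry on each face of some triangulation of $S$ by $M$ Euclidean triangles. A simplicial surface is a *universal triangulation* for a family of polyhedral surfaces if every member of the family is isometric to its image under some embedding in $\mathbb R^3$ that is affine on each triangle.

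**Previous results.** Burago and Zalgaller [BZ] proved that every orientable polyhedral surface has a PL isometric embedding. Their proof uses the Nash–Kuiper theorem, and the size of its output depends on the metric. Discussing this theorem in July 2026, Demaine and O'Rourke [DO] write: "We know of no upper bound on the number of triangles." Bern and Hayes [BH] construct flat foldings with layers, which give nearly isometric embeddings.

Uniform bounds are known for flat tori. Lazarus and Tallerie [LT] found a universal triangulation for them with 2434 triangles. Building on [S, DS, L], Doyle, Lander, Schwartz and Trettel [DLST] found one with 8 vertices, which is optimal. Lazarus and Tallerie asked whether other moduli spaces, in particular strata of translation surfaces, have universal triangulations. They pointed out that degenerations are much harder to handle already in genus two. To our knowledge, no bound independent of the metric was known for any stratum of genus at least two.

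**New results.**

**Theorem 1.** *There is an absolute constant $C$ such that every orientable polyhedral surface glued from $n$ triangles has a PL isometric embedding in $\mathbb R^3$ with at most $n^C$ triangles.*

**Theorem 2.** *There is an absolute constant $C$ such that, for all $g,m\ge0$, the orientable polyhedral surfaces of genus $g$ with at most $m$ cone points have a universal triangulation with at most $(g+m+2)^C$ triangles.*

The cone angles in Theorem 2 are unrestricted. A translation surface of genus $g\ge 2$ has at most $2g-2$ cone points, and cone points must be vertices of any realization. This gives:

**Corollary 3.** *For $g\ge2$, the translation surfaces of genus $g$, in all strata together, have a universal triangulation with $g^{O(1)}$ triangles. In general, a family of orientable polyhedral surfaces of a fixed genus has a universal triangulation if and only if its number of cone points is bounded.*

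**Method.** We cut $S$ into planar *pieces*, each having a single length scale, joined by annuli called *rods*. A rod consists of isosceles triangles that may be arbitrarily long, and the rods absorb every degeneration of the metric. We place one point in space for each piece and one segment for each rod. Each piece is pleated along a Voronoi diagram so that all its sites go to its point. This gives a map that is isometric but not injective. We then separate the sheets by a small deformation. The equations of a pleat describe lines on a hyperboloid, so they remain exactly solvable.

Folding Voronoi cells with all sites sent to one point goes back to Zalgaller's folding theorem [Z]; see [PY]. The pleats are a variant of the repeated reflections in [BZ]. Opening up a degenerate realization is also the strategy of [DS, L, DLST].

**Conventions.** The letters $C,c$ denote positive absolute constants. By subdividing, we may assume that $n$ exceeds any given absolute constant. We write $A\preceq B$ if $A\le n^CB$, and $A\approx B$ if $A\preceq B\preceq A$. A quantity is *polynomial* if it is $\preceq1$, and *negligible* if it is $O(e^{-cn})$. A triangle is *$s$-regular* if its sides and altitudes are $\approx s$.

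The parameters $N,\alpha,k,\mu,\theta,\delta$ are all $\approx1$ and are chosen in this order. The last parameter $\varepsilon$ may be arbitrarily small, and it does not affect the number of triangles.

## 2. Tame homeomorphisms

In this section all complexes are simplicial and of polynomial size. A subdivision is *tame* if the barycentric coordinates of its vertices are rational with polynomial denominators. A homeomorphism is *tame* if it is a simplicial isomorphism between tame subdivisions.

A triangle of a tame subdivision has relative area $\succeq1$. Hence a tame subdivision has polynomial size, and it cuts $s$-regular triangles into $s$-regular triangles. By Cramer's rule, two tame subdivisions have a tame common refinement, and tame maps preserve the property of having polynomial denominators. So tame maps can be glued along subcomplexes, and a composition of boundedly many tame maps is tame.

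**Lemma 4.** *Let $K_1,K_2$ be homeomorphic oriented triangulated surfaces.*

*(a) If they are spheres with one, two or three holes, every tame orientation-preserving homeomorphism $\partial K_1\to\partial K_2$ extends to a tame homeomorphism $K_1\to K_2$.*

*(b) If they are closed and connected, there is a tame homeomorphism $K_1\to K_2$.*

*Proof.* (a) Subdivide so that the boundary map is simplicial. Suppose first that the $K_i$ are disks, and number corresponding boundary vertices $1,\dots,r$ in cyclic order. Cone off $\partial K_i$ to get a triangulated sphere. By [FPP], this has a straight-line plane drawing with integer coordinates of polynomial size, with one of the added triangles as outer face. The drawing identifies $K_i$ with a simple lattice polygon.

Retriangulate that polygon by diagonals, using all $r$ boundary vertices, and map it simplicially onto the convex polygon with vertices $(j,j^2)$, $1\le j\le r$. Each step is tame, and the target is the same for $i=1,2$. This proves the disk case.

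If there are more holes, subdivide barycentrically. In each $K_i$, join corresponding vertices on two different boundary components by a simple edge path through the interior. Subdivide so that the two paths have equally many edges, and cut along them. The boundary map extends to the cut surfaces because it preserves orientation. After at most two cuts we are in the disk case, and the resulting map glues back.

(b) In genus zero, remove a triangle from each surface and use (a). In genus $g\ge1$ we use the theorem of [LPVV]: a triangulated orientable surface has a canonical system of $2g$ loops, each crossing each edge $O(1)$ times. Here *canonical* means that the loops cut the surface into a disk with boundary word $\prod a_jb_ja_j^{-1}b_j^{-1}$.

Triangulate the overlay of $K_i$ with these loops, obtaining an abstract complex $K_i'$ of polynomial size. Space its vertices equally along each edge of $K_i$, and apply (a) in each triangle of $K_i$. This gives a tame homeomorphism $K_i'\to K_i$. Finally, subdivide $K_1'$ and $K_2'$ so that corresponding loops have equally many edges, cut along the loops, and apply (a). ∎

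## 3. Pieces and rods

A *rod of length $D$* is an annulus made of $2k$ isosceles triangles $p_{j-1}p_jp_{j+1}$, $j\in\mathbb Z/2k$, all of whose legs $p_jp_{j+1}$ have length $D$. A *spike of length $D$* is a disk made of $k$ isosceles triangles with a common apex and legs of length $D$. The boundary polygons of rods and spikes are called *rings*.

**Proposition 5.** *There are polynomial integers $N,k\ge n$ such that, with $\alpha=1/(1000N)$, the surface $S$ decomposes along rings into rods, spikes and pieces with the following properties.*

1. *Each piece is a* main piece *or a* joint. *Each spike is attached to a main piece. The rods and joints are grouped into* chains
$$X,\ \text{rod},\ J,\ \text{rod},\ J',\ \text{rod},\ Y,$$
*where $J,J'$ are annular joints and $X,Y$ are main pieces, possibly equal. The three rods of a chain have lengths within a factor $1.01$ of one another. There are at most $N$ main pieces, chains and spikes in all.*

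2. *Each piece $X$ is a sphere with one, two or three holes, has no cone point, and is assigned a scale $s_X>0$. Along each of its rings lies a* buffer: *an annulus of $2k$ triangles, based alternately on its two boundary curves, with all sides in $[0.99h,1.01h]$ for some $h\approx s_X$. The buffers are disjoint. The rest of $X$, its* core, *has a triangulation by polynomially many $s_X$-regular triangles that divides each boundary side into equal parts.*

3. *For a rod or spike of length $D$, the adjacent buffers have $h\le\alpha D/10$. Moreover $D\succeq s_X$ for every piece $X$ of its chain or, for a spike, for the piece to which it is attached.*

*Proof.* **Step 1: a local length scale.** Let $S^\circ$ be $S$ minus its vertices. It has Euler characteristic $-n/2$, so its conformal class contains a complete hyperbolic metric of area $\pi n$.

By the collar theorem [B, Ch. 4], the cusps and the simple closed geodesics of length less than 1 have disjoint standard neighborhoods bounded by curves of length 1. There are $O(n)$ of these. Define a conformal metric $g_0$ by making them flat cylinders of circumference $2\pi$ and multiplying hyperbolic lengths by $2\pi$ elsewhere. Off the cylinders, the injectivity radius is at least $c$. Together with the explicit form of the collar metric, this shows that every point is the center of a conformally embedded unit disk on which:

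- the logarithms of the densities of $g_0$ and of the hyperbolic metric are $C$-Lipschitz;
- the density of $g_0$ lies between $c$ and $C$.

Write the flat length element of $S$ as $e^u$ times that of $g_0$. We claim that
$$u \text{ is } Cn\text{-Lipschitz with respect to } g_0. \tag{1}$$

Let $G$ be the logarithm of the ratio of the flat to the hyperbolic length element. Then $\Delta_{\rm hyp}G=-1$, and $G\to-\infty$ at the punctures. Integration by parts against the compactly supported function $\min\{(G-s)_+,t-s\}$ gives
$$\int_{\{s<G<t\}}|\nabla G|^2\le\pi n(t-s)\qquad(s<t).$$
In one of the disks above, the logarithm of the flat density is harmonic. Let $\omega$ be its oscillation on the concentric disk of radius $1/2$. If $\omega$ exceeds a constant, the maximum principle gives $s<t$, with $t-s\ge\omega-C$, such that $G$ takes both values $s,t$ on every concentric circle of radius between $1/2$ and $1$. The integral is then at least $c(t-s)^2$. Hence $\omega\le Cn$, and the gradient estimate for harmonic functions proves (1).

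Put $\sigma=e^u/n^2$. By (1), $\sigma$ is $\frac1{100}$-Lipschitz in the flat metric. On a coordinate disk of radius $c/n$, the developing map $f$ of the flat metric satisfies $|f'/f'(0)-1|<1/2$. So the flat ball of radius $100\sigma(x)$ about any $x\in S^\circ$ is an embedded Euclidean disk.

We shall use the following form of Delaunay refinement (compare [R]).

*Meshing fact.* Let $0<\sigma'\le\sigma$ be $\frac1{100}$-Lipschitz, and let $\Sigma\subset S^\circ$ be a compact subsurface bounded by polygons. Suppose that at each boundary vertex $p$ the sides have length at most $2\sigma'(p)$ and all other vertices are at distance at least $\sigma'(p)/2$. Suppose also that the closed diametral disk of each side contains no third vertex. Then $\Sigma$ has a triangulation, without new boundary vertices, whose sides and altitudes are within a constant factor of $\sigma'$.

To see this, exhaust $S^\circ$ by adding points $x$ at distance at least $3\sigma'(x)$ from all earlier points. The new points avoid the diametral disks, so the boundary sides are edges of the Delaunay triangulation. Its edges have length at least $c\sigma'$, and its circumradii are at most $C\sigma'$.

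**Step 2: the long cylinders.** Write the cylinders of $g_0$ in a coordinate $z=x+iy$, with $y\in\mathbb R/2\pi\mathbb Z$ and $0<x<\ell$; for a cusp take $-\infty<x<\ell$. Call a cylinder *long* if it is a cusp or if $\ell\ge10n$. For cusps, ignore all lower bounds on $x$ in what follows.

On a long cylinder, $u_x-iu_y$ is holomorphic and bounded by $Cn$. The constant term $\kappa$ of its Laurent series in $e^z$ is real. After reversing the cylinder if necessary, $0\le\kappa\le Cn$. At a cusp there are no negative powers, and $2\pi\kappa>0$ is the total angle at the vertex.

By Cauchy's estimates, on $n\le x\le\ell-n$ the developing map satisfies, up to a constant factor that we suppress,
$$f'(z)=e^{\kappa z}(1+\eta(z)),\qquad \eta=\sum_{j\ne0}\eta_je^{jz}\ \text{ negligible}.$$
On $2n\le x\le\ell-2n$ we now find a coordinate $\zeta$, with $\zeta-z$ negligible, in which the flat metric is exactly
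$$e^{\kappa\operatorname{Re}\zeta}\,|d\zeta|. \tag{2}$$

*Exact case: $\kappa\le1/2$, or a cusp.* The function $\chi=\sum\eta_je^{jz}/(\kappa+j)$ is periodic and negligible, and $(e^{\kappa z}\chi)'=e^{\kappa z}\eta$. Take $\zeta=z+\kappa^{-1}\log(1+\kappa\chi)$, or $\zeta=z+\chi$ if $\kappa=0$. The deck transformation is exactly $\zeta\mapsto\zeta+2\pi i$.

*Remaining case: $\kappa>1/2$.* Normalize $f(n)=0$. For $|y|\le10\pi$, integration gives $f=e^{\kappa z}/\kappa$ up to a negligible relative error. Define $\zeta$ there by $f=e^{\kappa\zeta}/\kappa$. The deck transformation acts by $f\mapsto e^{2\pi i\kappa}f+b$, where $|b|=|f(n+2\pi i)|\le Ce^{\kappa n}$. It therefore differs from $\zeta\mapsto\zeta+2\pi i$ by a displacement of flat length $|b|$. This is negligible relative to $e^{3\kappa n}$.

**Step 3: cutting the rest.** In each long cylinder, inscribe polygons with sides between $\sigma$ and $2\sigma$ in the circles $x=3n-1/n$ and $x=\ell-3n+1/n$, and delete the part between them. At a cusp, use only the second polygon and delete the punctured disk it bounds. The remaining compact surface $\Sigma$ has $g_0$-area $O(n^2)$. The meshing fact, with $\sigma'=\sigma$, triangulates it with polynomially many triangles.

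Call *cells* the boundary circles of $\Sigma$ and the simplices not contained in $\partial\Sigma$. The *weight* of a cell is the maximum of $u$ on that cell and on the boundary circles it meets. It is within $C$ of every value of $u$ on the cell. Rank the cells by increasing weight, breaking ties by taking circles first and then simplices by increasing dimension. Each simplex then comes after its faces and after the circles it meets.

Let $\tau$ be the function, linear on the barycentric subdivision, that equals the rank on each boundary circle and at the barycenter of each other cell. The boundary circles are local minima of $\tau$. The other barycenters of vertices, edges and triangles are respectively minima, simple saddles and maxima, with distinct integer values. Since $S$ is orientable, the half-integer level curves cut $\Sigma$ into disks, annuli and pairs of pants. The components that meet $\partial\Sigma$ are annuli.

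A component between the levels $j\pm\frac12$ meets only triangles containing both a point with $\tau\le j$ and a point with $\tau\ge j$. On it, $u$ is therefore within $C$ of the weight of the $j$th cell. So $\sigma$ is constant up to a bounded factor on each component.

The level curves are edge cycles of a tame subdivision. Thus they have polynomially many sides in all, their sides are $\approx\sigma$, and their angles on both sides are $\succeq1$. Nonadjacent sides are at distance $\succeq\sigma$ from each other, and all sides are at distance $\succeq\sigma$ from $\partial\Sigma$.

Let $N$ be $n$ plus the total number of components, level curves and long cylinders. This fixes $\alpha$.

**Step 4: rods and spikes.** The widths in this step do not depend on $k$, which is taken to be a sufficiently large power of $n$.

*Along a level curve.* Round the corners by circular arcs of radius $\approx\sigma$. We obtain $C^1$ curves of length $\approx\sigma$ with disjoint embedded normal collars of half-width $\rho\approx\sigma$. Decrease $\rho$ so that the curvature is at most $1/(n\rho)$.

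On each of the parallel curves at distances $0,\rho/4,\rho/2$, choose $k$ equally spaced points, with spacing $h$. On each chord between consecutive points erect, on the positive side, an isosceles triangle with legs $D=\rho/8$. Its apex is within $O(h/n)$ of the point at normal distance $\sqrt{D^2-h^2/4}$ over the midpoint of the arc. Joining consecutive apexes therefore completes a rod. The three rods and the two annuli between them form a chain.

*In a long cylinder that is not a cusp.* Put $E=e^{\kappa(\ell-3n)}$. In the model (2), the annulus $3n\le\operatorname{Re}\zeta\le\ell-3n$ has width at least $cE/n$. Divide it by circles into three annuli of equal width, separated by two gaps of width $E/n^2$. Circumference is an affine function of flat distance, so the gaps have circumference $\approx E$. They will be the joints.

In each of the three annuli, put $p_j$ at $\operatorname{Im}\zeta=j\pi/k$ for $0\le j<2k$. Place it on the boundary circle with larger $\operatorname{Re}\zeta$ for even $j$, and on the other circle for odd $j$. In the exact case these points span a rod, by symmetry. Its length $D$ is the width of the annulus times $1+O(1/n)$.

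In the remaining case, the closing vertex $p_{2k}=p_0$ is displaced by $|b|$ from its model position. Move $p_{2k-1}$ so that its two legs again have length $D$. Since $\kappa>1/2$, the triangle $p_{2k-2}p_{2k-1}p_{2k}$ is $E$-regular. So $p_{2k-1}$ moves by $\preceq|b|$, which is negligible relative to the sides of both rings. Again we obtain a rod.

*At a cusp.* The disk $\operatorname{Re}\zeta\le\ell-3n$, completed by its vertex, is a round cone. Its radius is at least $c/n$ times its circumference. An inscribed regular $k$-gon bounds a spike.

**Step 5: buffers and cores.** The main pieces are the remaining complementary components. They correspond to the components of Step 3 and have the same topology. Let $s_X$ be any value of $\sigma$ on $X$. On each piece $\sigma\approx s_X$, and the area is $\preceq s_X^2$. Properties 1 and 3 hold once $k$ is large.

Every ring has sides $h(1+O(1/n))$, for some $h\approx s_X$, and angles $\pi+O(1/n)$. Erect an equilateral triangle on each side, inside the piece, and join consecutive apexes. This gives the buffers. Divide each boundary side of the core into equal parts of length between $s_Xn^{-C}$ and $2s_Xn^{-C}$, with $C$ large. The meshing fact with $\sigma'=\min(\sigma,s_Xn^{-C})$ then gives property 2. ∎

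## 4. A framework in space

### 4.1 Centers and axes

The *spindle* of a segment $OO'$ is the convex set of points $x$ with $\angle xOO'\le3\alpha$ and $\angle xO'O\le3\alpha$.

**Lemma 6.** *There is $\mu\approx1$ with the following property. To each rod or spike assign a number $d$ sufficiently close to its length $D$. Then one can choose, continuously in these numbers, a center $O_X\in\mathbb R^3$ for each piece and an axis segment of length $d$ for each rod or spike, so that:*

- *the axis of a rod joins the centers of its two pieces, and the axis of a spike starts at the center of its piece;*
- *the balls $\mathcal B_X=B(O_X,\mu s_X/10)$ are disjoint, and have radius less than $D/10$ for each incident axis;*
- *a spindle meets only the balls centered at its ends;*
- *two spindles meet only at a common end, where their axes make an angle of at least $10\alpha$.*

*Proof.* Choose $\mu$ so that $N\mu s_X\le\alpha D$ for all the pairs in Proposition 5(3). List the main pieces by increasing scale, $s_1\le s_2\le\cdots$. Put their centers on a vertical line, at heights $\mu(s_1+\dots+s_i)$. For $i\ne j$,
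$$\mu\max(s_i,s_j)\le|O_i-O_j|\le N\mu\max(s_i,s_j).$$
Give each chain and each spike its own half-plane bounded by this line, with angles at least $2\pi/N$ between the half-planes. Draw the axis of a spike horizontally in its half-plane.

Consider a chain from $X$ to $Y$, with $O_X$ at least as high as $O_Y$. Then $|O_X-O_Y|\le\alpha D$. Draw the first axis from $O_X$ at elevation $30^\circ$. The other two lengths determine a nearly equilateral path $O_XO_JO_{J'}O_Y$ in the half-plane. Its last segment leaves $O_Y$ at an elevation between $-35^\circ$ and $-25^\circ$. The first and last spindles lie respectively above $O_X$ and below $O_Y$. So the assertions hold within one chain.

The spindles and joint balls of a chain or spike lie within dihedral angle $10\alpha$ of its half-plane, and they meet the vertical line only at the centers of its main pieces. This separates different chains and spikes.

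Finally, each of these sets is seen from one of those centers, say $O_X$, at elevations in $[-45^\circ,45^\circ]$. Its distance from any other main center $O_Z$ is therefore at least $|O_X-O_Z|/\sqrt2>\mu s_Z/10$. ∎

Until Section 7 we take $d=D$.

### 4.2 Direction maps

For each piece $X$ we define a map $\varphi_X:X\to\mathbb R^3\setminus\{0\}$, which will specify directions from $O_X$.

Around the line of each axis choose half-planes $H_j$, $j\in\mathbb Z/2k$, at successive angles $\pi/k$. Let $\nu_j$ be the unit vector perpendicular to the axis that points into $H_j$. Label the ring vertices of a spike $p_0,p_2,\dots,p_{2k-2}$.

Consider a ring of $X$. Let $e$ be the unit vector from $O_X$ along the corresponding axis, and put $\beta=(1+4\alpha^2)^{-1/2}$. At the ring vertices set
$$\varphi_X(p_j)=\beta(e+\alpha\nu_j). \tag{3}$$
Send the apex of the buffer triangle based on $p_{j-1}p_{j+1}$ to the unit vector $\beta(e+2\alpha\nu_j)$, and extend affinely over the buffer triangles. This maps the buffer homeomorphically, with Lipschitz constant at most $C\alpha/h$, onto the region between two concentric coplanar regular $k$-gons. Call the inner one the *port*. The *port cone* is the convex cone with apex $O_X$ spanned by the directions of the port.

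Let $P_X$ be the convex hull of two sets: the outer $k$-gons, and a maximal $\frac1{10}$-separated set of unit vectors at distance at least $\frac1{10}$ from each of the vectors $e$. The polytope $P_X$ contains the ball of radius $1/2$, and the outer $k$-gons are among its faces. Its vertices lie on the unit sphere at mutual distances $\succeq1$. Triangulating its faces by diagonals therefore gives polynomially many $1$-regular triangles.

Orient $S$, and orient $\partial P_X$ by its outward normal. Choose the sense of rotation of the $H_j$ so that the buffer map preserves orientation at one end of the axis. For a rod, it then preserves orientation at the other end too. Indeed, the two pieces lie on opposite sides of their parallel rings, and $e$ is reversed.

Lemma 4(a) now extends the buffer maps over the core. We obtain a homeomorphism
$$\varphi_X:X\longrightarrow\partial P_X\setminus(\text{open ports}).$$
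Call *tiles* the buffer triangles and the triangles of the resulting tame subdivision of the core. There are polynomially many tiles, all $s_X$-regular. The map $\varphi_X$ takes each tile affinely onto a $1$-regular triangle in a face of $P_X$.

## 5. Sites and ridges

Fix a piece $X$, and use units in which $s_X=1$. Choose $\theta\approx1$, $\theta\le1$, smaller than all sides and angles of the core tiles. Let $\delta=n^{-C}$ with $C$ large; in particular $\delta\ll\theta^2$ and $\delta\ll h$. Put
$$\lambda(x)=\delta+\tfrac1{100}\operatorname{dist}(x,\text{core}).$$
Set $\theta_T=\theta$ for a core tile $T$, and $\theta_T=1$ for a buffer tile.

We choose a finite set of *sites* that contains all tile vertices. The segments between consecutive sites on a tile side are called *teeth*.

**Lemma 7.** *One can choose polynomially many sites so that each ring side is a single tooth and the following hold for the sites of each tile $T$.*

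*(a) The closed diametral disk of a tooth contains no third site.*

*(b) Distinct sites $p,q$ satisfy $|p-q|\ge c\,\theta_T\lambda(p)$.*

*(c) If $p$ is a site nearest to $x\in T$, then $|x-p|\le C\lambda(p)$.*

*(d) No four sites lie on a circle.*

*Proof.* On each edge of a core tile, put sites at distances $\delta,2\delta,\dots,m_0\delta$ from both ends, where $m_0=\lceil10/\theta\rceil$. Divide the middle of the edge into teeth of length in $[\delta,1.1\delta]$. This is the device of concentric shells from [R].

On a buffer edge from a ring to the core, give the first tooth length $0.6h$. Divide the rest of the edge into parts on which $\int dt/\lambda$ lies in $[1,1.02]$. Call these first teeth and the ring sides *long*. Every other tooth has length between $0.9\lambda$ and $1.1\lambda$, with $\lambda$ evaluated at any of its points.

To prove (a), consider a tooth occupying the distances $[t_1,t_2]$ from a corner of $T$, and a site at distance $r$ from that corner on the other side through it.

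In a core tile, if $t_2\le m_0\delta$, then $r\notin(t_1,t_2)$, so the site is outside the disk. Otherwise the tooth is at distance at least $m_0\delta\sin\theta>2\delta$ from the other side.

In a buffer tile, the corner angle $\omega$ satisfies $0<\cos\omega\le0.52$. The site lies in the disk exactly when
$$r^2-(t_1+t_2)r\cos\omega+t_1t_2\le0.$$
If $t_1=0$, this fails because the two first teeth at a corner have ratio at least $0.59$. If $t_1>0$, then $t_2\le3t_1$ and the discriminant is negative.

Property (b) holds for the sites chosen so far, because each tooth at $p$ has length at least $0.9\lambda(p)$ and the angles of $T$ are at least $\theta_T$.

Now add sites $x\in T$ for as long as there is a point $x$ that lies outside all closed diametral disks of the teeth and is at distance at least $\lambda(x)$ from all sites of $T$. This preserves (a) and (b), and it stops after polynomially many steps.

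For (c), suppose $|x-p|>3\lambda(p)$. Let $y$ be the point of $[p,x]$ at distance $3\lambda(p)$ from $p$. Then $p$ is a nearest site to $y$, and $\lambda(y)\le1.03\lambda(p)$. By maximality, $y$ lies in the diametral disk of a tooth. That tooth has length at least $3\lambda(p)$, so it is long. Hence $y$ is within $0.72h$ of a ring vertex. Ring vertices are at distance at least $0.8h$ from the core, so $\lambda(p)\ge ch$. Since $|x-p|\le1.01h$, property (c) follows.

Finally, any four cocircular sites of $T$ include one that is not a tile vertex, because the tile vertices on $T$ are its three corners and possibly further points on one side. Perturb slightly the sites that are not tile vertices, keeping boundary sites on their edges. This achieves (d) and preserves (a)–(c). ∎

In each tile, form the Voronoi diagram of the sites of that tile. By (a), it meets the boundary of the tile exactly at the midpoints of the teeth. By (d), each interior Voronoi vertex has exactly three nearest sites.

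A *ridge* is either an edge of one of these diagrams or the altitude from the apex of an isosceles triangle of a rod or spike. Each ridge $[v,w]$ lies on the perpendicular bisector of two associated sites $p,q$; for an altitude, these are the ends of the base. There are polynomially many ridges, and the triangles $pvw$ and $qvw$ triangulate $S$.

To each ridge we assign a *wall*, which is a planar sector in space.

- For a ridge $[v,w]$ in $X$, the wall has apex $O_X$ and is spanned by $\varphi_X(v)$ and $\varphi_X(w)$.
- For an altitude whose foot $w$ is the midpoint of a ring side $p_{j-1}p_{j+1}$ of $X$, the wall has apex $O_X$ and is spanned by $e$ and $\varphi_X(w)$. It lies in $H_j$.

**Lemma 8.** *Let $A=\angle vpw$, and let $B$ be the angle of the wall. If $\delta$ is a sufficiently small power of $n$, then $0<B<A\preceq B$ for every ridge.*

*Proof.* For an altitude, $A>1$ and $B=\arctan(\alpha\cos(\pi/k))$.

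For a ridge in a tile $T$, put $L=|p-q|/2$. Then
$$A=\int_{[v,w]}\frac{L}{|x-p|^2}\,|dx|.$$
By Lemma 7,
$$\frac{c\,\theta_T}{\lambda(p)}\,|v-w|\le A\le\frac{|v-w|}{L}\preceq|v-w|.$$
Since $P_X$ lies between the balls of radii $1/2$ and $1$, the angle $B$ is within a factor 2 of $|\varphi_X(v)-\varphi_X(w)|$. Thus $B\approx|v-w|$, with bounds independent of $\delta$, and so $A\preceq B$.

In the core, $\lambda=\delta$, so $A>B$ for small $\delta$. In a buffer, $A\ge c|v-w|/h$ and $B\le C\alpha|v-w|/h$. These constants are absolute and $\alpha<1/n$, so again $A>B$. ∎

We also take $\delta\ll\mu$. By Lemma 7(c), every point of a core tile is then within $\mu s_X/20$ of its nearest site.

## 6. Stable pleats

**Lemma 9.** *Let $[v,w]$ be a segment on the perpendicular bisector of distinct points $p,q\in\mathbb R^2$, and let $A=\angle vpw$. Let $W\subset\mathbb R^3$ be a planar sector with apex $O$ and angle $B\in(0,A)$.*

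*(a) There are points $c_0=v,c_1,\dots,c_M=w$ in order on the segment, with $2\le M\le CA/B$, and a simple polygonal path $x_0\dots x_M$ in $W$, such that each triangle $Ox_ix_{i+1}$ is congruent to $pc_ic_{i+1}$. The points $x_0$ and $x_M$ lie on the first and second boundary rays of $W$, and the other $x_i$ lie in its relative interior.*

*(b) This configuration is stable in the following sense. Let $a,b$ be points tending to $O$, and let $\Pi$ be a plane tending to the plane of $W$. Put*
$$Q=\{(x,c)\in\Pi\times\mathbb R^2:\ |x-a|=|c-p|,\ |x-b|=|c-q|\}.$$
*Suppose that $(x_0',c_0')$ and $(x_M',c_M')$ lie in $Q$ and tend to $(x_0,c_0)$ and $(x_M,c_M)$. Then eventually there are $(x_i',c_i')\in Q$, for $0<i<M$, tending to $(x_i,c_i)$, such that $|x_i'-x_{i+1}'|=|c_i'-c_{i+1}'|$ for all $i$.*

*Proof.* (a) Parametrize $[v,w]$ by the angle $t\in[0,A]$ seen from $p$, and let $r(t)$ be the distance to $p$. Suppose first that $r$ is monotone.

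Choose a continuous function $\psi:[0,A]\to[0,B]$ with slopes $\pm1$, as follows. It rises from $0$ to $2B/3$. It then goes down and up $m=\lceil3A/(2B)\rceil$ times, each time by $(A-B)/(2m)<B/3$. Finally it rises to $B$.

Take the path in $W$ with polar coordinates $(r(t),\psi(t))$. On each interval of constant slope, it is a rotated or reflected copy of the corresponding part of $[v,w]$. It is simple because $r$ is strictly monotone.

If $r$ has an interior minimum, split $[0,A]$ there, split the angle $B$ in the same proportion, and treat the two parts in the two subsectors. Both slopes at the junction are $+1$, so the junction is not a vertex. In either case, the interior vertices are exactly the points where the slope changes.

(b) The difference of the two squared equations defining $Q$ is linear. It expresses the component of $c$ along $q-p$ as an affine function of $x$. So $Q$ is a quadric in three variables: $x\in\Pi$, and the coordinate $y$ of $c$ along the bisector, measured from the midpoint of $pq$. Its equation tends to
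$$|x-O|^2-y^2=|p-q|^2/4.$$
This is a hyperboloid of one sheet. The segments from $(x_i,c_i)$ to $(x_{i+1},c_{i+1})$ lie on it. Consecutive segments are not collinear, so their lines belong to opposite rulings.

Nearby quadrics are doubly ruled, and their rulings vary continuously. Choose lines of $Q$ tending to these $M$ lines, with the first through $(x_0',c_0')$ and the last through $(x_M',c_M')$. Consecutive lines meet, at points $(x_i',c_i')$ tending to $(x_i,c_i)$.

Along any line contained in $Q$, the identity $|x-a|^2=|c-p|^2$ holds. Comparing its quadratic terms shows that $x$ and $c$ move at equal speeds. ∎

## 7. Proof of Theorem 1

Apply Lemma 9(a) to every ridge and its wall, and send every site of $X$ to $O_X$. The definitions agree at the ends of the ridges. In particular, the apex of a rod triangle is at distance $D$ from the ends of its base, so it goes to the other end of the axis.

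We obtain a map $F_0:S\to\mathbb R^3$ that is isometric on all the triangles $pc_ic_{i+1}$ and $qc_ic_{i+1}$. By Lemma 8, there are polynomially many of them. We deform $F_0$ into an embedding without changing their number.

### 7.1 The deformation

Let $\varepsilon>0$ be small. For rods and spikes respectively, define $d$ near $D$ by
$$(d-2\beta\varepsilon)^2+\Big(2\alpha\beta\varepsilon\sin\frac{\pi}{2k}\Big)^2=D^2,\qquad (d-\beta\varepsilon)^2+(\alpha\beta\varepsilon)^2=D^2. \tag{4}$$
Move the centers and axes according to Lemma 6, and carry the half-planes $H_j$ along continuously. Keep $\varphi_X$ fixed on the core. Redefine it by (3) at the ring vertices, and affinely on the buffer triangles. Define ports and walls as before.

For $\varepsilon=0$, the cones at $O_X$ spanned by the triangles $\varphi_X(pvw)$, together with the port cones, tile $\mathbb R^3$. For small $\varepsilon$ they still do, with the same incidences, since a geodesic triangulation of the sphere is stable under small movements of its vertices.

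Send each site $p$ of $X$ to
$$a_p=O_X+\varepsilon\varphi_X(p),$$
and send the apex of each spike to the free end of its axis. By (4), the ends of every leg go to points at distance exactly $D$. Also $a_{p_j}\in H_j$.

Next let $v$ be an interior Voronoi vertex of a tile of $X$. We seek a point $c_v$ near $v$ and a point $x_v=O_X+t\varphi_X(v)/|\varphi_X(v)|$ such that
$$|x_v-a_p|^2=|c_v-p|^2$$
for the three nearest sites $p$. For $\varepsilon=0$, a solution is $c_v=v$ and $t=r$, the circumradius of these sites. The Jacobian in $(t,c_v)$ has rows $2(r,\,p-v)$. It is invertible because the three sites are not collinear. So the solution persists for small $\varepsilon$.

If $v$ is the midpoint of a tooth of length $2L$, we solve the same equations for the two ends of the tooth, with $c_v$ restricted to the tooth. The Jacobian now has rows $2(L,\pm L)$ and is again invertible. This one solution serves the ridges on both sides of the tooth.

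Both ends of every ridge now satisfy the hypotheses of Lemma 9(b), with $a=a_p$, $b=a_q$, and $\Pi$ the plane of the wall. That lemma gives points $c_i'$ on $S$ and $x_i'$ in space.

For small $\varepsilon$, the triangles $pc_i'c_{i+1}'$ and $qc_i'c_{i+1}'$ still triangulate every tile and every triangle of a rod or spike. They are congruent to $a_px_i'x_{i+1}'$ and $a_qx_i'x_{i+1}'$. This defines a continuous map $F:S\to\mathbb R^3$ that is isometric on each triangle.

Each path $\gamma=x_0'\dots x_M'$ is still simple, and it lies in the interior of its wall except for its ends. The image of the triangles at $p$ along one ridge is the union $a_p*\gamma$ of the segments from $a_p$ to $\gamma$. We call it a *fan*.

### 7.2 Injectivity

**Pieces.** The fan belonging to a triangle $pvw$ of $X$ lies in the simplicial cone at $O_X$ spanned by $\varphi_X(p),\varphi_X(v),\varphi_X(w)$. Its apex $a_p\ne O_X$ lies on the first edge of this cone, and the simple path $\gamma$ lies in the opposite face. So the fan is an embedded disk. It meets the three faces of the cone exactly in $\gamma$, $[a_p,x_v]$ and $[a_p,x_w]$.

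Since these cones and the port cones tile space, $F$ is injective on $X$. Moreover, $F(X)$ meets each port cone exactly in the image of the corresponding ring, which lies on the boundary of that cone.

The same argument applies to $X$ together with its spikes. For a spike, use the simplicial cones spanned by $\varphi_X(p),\varphi_X(w),e$, where $w$ is the midpoint of a ring side and $p$ is an end of that side. These cones tile the port cone.

**Rods stay in their port cones.** Consider a rod between $X$ and $Y$, and one of its triangles, with base of length $2L$ on $X$. Put $\vartheta=\arcsin(L/D)$. By Proposition 5(3), $\vartheta<\alpha/10$.

For $\varepsilon=0$, let $x\neq O_Y$ be the image of the point of the altitude at distance $y$ from the base. Then $\rho=|x-O_Y|\le D\cos\vartheta-y$. Therefore
$$|x-O_X|^2=L^2+y^2\le L^2+(D\cos\vartheta-\rho)^2=D^2+\rho^2-2D\rho\cos\vartheta.$$
By the law of cosines, $\angle xO_YO_X\le\vartheta$. So $x$ is interior to the port cone at $Y$. Unless $y=0$, it is also interior to the port cone at $X$, by the definition of the wall. The same holds with $X$ and $Y$ exchanged.

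Consequently, for small $\varepsilon$, all vertices of the image of the rod lie in both port cones. The only ones on the boundary of the port cone at $X$ are the images of the vertices and subdivision points of the ring of $X$. By convexity, the image of the rod lies in both cones, hence in its spindle. It meets the boundary of each cone only in the image of the corresponding ring. In particular, it meets $F(X)$ and $F(Y)$ only there. The same estimate shows that the image of a spike lies in its spindle.

**Rods are embedded.** Write $a_j=a_{p_j}$, and let $\gamma_j\subset H_j$ be the path starting at $a_j$. The wedge between $H_j$ and $H_{j+1}$ contains two fans, $a_{j+1}*\gamma_j$ and $a_j*\gamma_{j+1}$. Each is an embedded disk that misses the line of the axis and meets the two half-planes only in its path and its apex. It suffices to show that these two fans meet only in $[a_j,a_{j+1}]$.

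Say $a_j$ is near $O_X$ and $a_{j+1}$ is near $O_Y$. Let $\Pi$ be the plane through $a_j$, $a_{j+1}$ and the midpoint $Z$ of the axis. It does not contain the axis, so it separates $O_X$ from $O_Y$.

The plane $\Pi$ meets the plane of $H_j$ in the line $a_jZ$, which tends to the line of the axis as $\varepsilon\to0$. The vertices of $\gamma_j$ other than $a_j$ tend to points of $H_j$ off the axis. For small $\varepsilon$, they therefore lie strictly on the same side of the line $a_jZ$ as $O_Y$.

Hence $a_{j+1}*\gamma_j$ lies on the side of $\Pi$ containing $O_Y$, and it meets $\Pi$ only in $[a_j,a_{j+1}]$. By symmetry, the other fan lies on the side containing $O_X$. So $F$ is injective on the rod.

**Different parts.** The image of the core of $X$ lies in $\mathcal B_X$, by the choice of $\delta$. The image of a buffer of $X$ lies within distance $2h\le\alpha D/5$ of $O_X$, and within angle $3\alpha$ of the corresponding axis. So it lies in that spindle, and it misses both the ball and the buffer image at the other end.

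No center lies in the image of its own piece or of an adjacent rod or spike. Lemma 6 therefore excludes all intersections not already considered.

There are finitely many conditions on $\varepsilon$, and each holds for all sufficiently small $\varepsilon>0$. Thus $F$ is a PL isometric embedding with polynomially many triangles. ∎

## 8. Proof of Theorem 2

Let $S$ have genus $g$ and at most $m$ cone points. Put $m'=\max(m,3)$, and mark $m'$ points that include all the cone points. There is a triangulation of $S$ by Euclidean triangles, not necessarily simplicial, with exactly these vertices; for instance, a Delaunay triangulation [BS]. It has $n=2m'+4g-4$ triangles.

Theorem 1 gives a PL isometric embedding $F$ that is affine on the triangles of a triangulation $K$ of polynomial size. Since $F$ is injective, $K$ is simplicial.

Fix a simplicial triangulation $K_0$ of the orientable surface of genus $g$ with $O(g+1)$ triangles. Lemma 4(b) gives a tame homeomorphism $f:K_0\to K$. It is affine on the triangles of a subdivision of $K_0$ whose barycentric coordinates have denominators at most $R=n^C$. The bound $R$ does not depend on $S$.

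In each triangle of $K_0$, draw every line through two points whose barycentric coordinates have denominators at most $R$. There are polynomially many such lines. Triangulate the resulting cell decomposition of $K_0$, and call the result $\mathcal U$.

The complex $\mathcal U$ has polynomial size and depends only on $g$ and $m$. It refines every subdivision of $K_0$ with denominators at most $R$. Hence $F\circ f$ is an embedding that is affine on each triangle of $\mathcal U$, and its image is isometric to $S$. ∎

## 9. Remarks

The triangulation in Theorem 1 cannot be required to refine the given one. The unit square torus can be glued from two triangles with arbitrarily long sides, whereas any isometric image of it has diameter less than 1.

We have not computed the exponent $C$. If all given vertices are cone points, at least $n$ triangles are necessary, and we do not know whether $O(n)$ always suffice. We also do not claim that the realizations of $\mathcal U$ can be chosen continuously in the metric.
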